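\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title[Zilber's trichotomy in positive characteristic]{Zilber's trichotomy for differentially closed fields in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\cb}{Cb}
\DeclareMathOperator{\imp}{imp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\UU}{U}
\newcommand{\dcf}{\mathrm{DCF}}
\newcommand{\scf}{\mathrm{SCF}}
\newcommand{\bdcf}{B\text{-}\mathrm{DCF}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\ka}{\mathbf{k}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
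\newcommand{\Cinf}{\mathfrak{C}^{p^{\infty}}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
We prove Zilber's trichotomy for all minimal types in differentially closed fields of positive characteristic, with no restriction on transcendence degree. The main step concerns separably closed fields of infinite degree of imperfection. We show that a minimal type there which is not locally modular lives in a type-definable subfield of finite degree of imperfection, where a theorem of Hrushovski and Delon applies. For fields with free operators, we obtain the trichotomy for minimal types of finite relative degree of imperfection.
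\end{abstract}

\section{Introduction}

The aim of this paper is to prove Zilber's trichotomy for $\dcf_p$, the theory of differentially closed fields of characteristic $p>0$. This theory is the simplest member of a family introduced by Beyarslan, Hoffmann, Kamensky and Kowalski \cite{BHKK}. Fix a field $\ka$ of characteristic $p$ and a finite local $\ka$-algebra $B\neq\ka$ with residue field $\ka$, such that $b^p=0$ for all $b$ in the maximal ideal. A \emph{$B$-operator} on a field $K\supseteq\ka$ is a $\ka$-algebra map $\partial:K\to K\otimes_{\ka}B$ lifting the identity. By \cite{BHKK}, fields with a $B$-operator have a stable model companion $\bdcf$. For $B=\mathbb{F}_p[Y]/(Y^2)$ it is the theory $\dcf_p$ studied by Wood \cite{Wo}.

In characteristic zero, Moosa and Scanlon \cite{MS} proved Zilber's dichotomy for finite-dimensional types in fields with free operators, using the jet spaces of Pillay and Ziegler \cite{PZ}. It is pointed out in \cite[Section 5.1]{BHKK} that in positive characteristic the trichotomy is open already for $\dcf_p$. It is known for separably closed fields of \emph{finite} degree of imperfection, by work of Hrushovski \cite{Hr96} and Delon \cite{De98} based on Zariski geometries \cite{HZ}. However, models of $\dcf_p$ have infinite degree of imperfection. More recently, Kowalski, Le\'on S\'anchez and Martin-Pizarro \cite{KLM} described forking in $\dcf_p$ and found strongly minimal sets with trivial geometry.

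For a monster model $\CC$, let $\Cinf=\bigcap_n\CC^{p^n}$. This is a minimal type-definable algebraically closed field. Our main result is the following.

\begin{theorem}\label{main}
Let $q$ be a minimal type in $\dcf_p$, real or imaginary. Then exactly one of the following holds.
\begin{enumerate}
\item The geometry of $q$ is trivial.
\item The type $q$ is non-orthogonal to the generic type of a minimal locally modular type-definable group.
\item The type $q$ is non-orthogonal to the generic type of $\Cinf$.
\end{enumerate}
\end{theorem}

Most of the difficulty lies in the underlying field, which is a model of $\scf_{p,\infty}$. Minimal types of a separably closed field can have infinite transcendence degree \cite{CW,BD}. When the degree of imperfection is infinite, their equations can also involve infinitely many elements of a $p$-basis. We show that for non-locally modular types, finitely many elements control all the realizations.

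\begin{theorem}\label{pure}
Let $q$ be a minimal type of a finite real tuple in $\scf_{p,\infty}$, and assume that $q$ is not locally modular.
\begin{enumerate}
\item There is a finite set $C\subset\CC$ such that all realizations of some non-forking extension of $q$ have their coordinates in the field $\bigcap_n\CC^{p^n}(C)$.
\item The type $q$ is non-orthogonal to the generic type of $\Cinf$.
\end{enumerate}
\end{theorem}

The field in (1) has finite degree of imperfection, and we deduce (2) from (1) and the theorem of Hrushovski and Delon. The proof of (1) does not use Zariski geometries. We regard the realizations of $q$ as points of the field $\KK$ they generate, and prove that the closure of one point inside $\KK$ has a finite $p$-basis over the base. To do so, we place two curves of a two-dimensional family infinitesimally close to each other in a Hahn field, and perturb one of them along a deep element of that $p$-basis. Hrushovski's theorem on unimodularity \cite{Hr92} then provides infinitely many points inside such a closure, and minimality spreads the finiteness to all points.

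For an arbitrary $B$ we obtain the following. In particular, it gives the positive characteristic counterpart of the dichotomy in \cite{MS} for these theories.

\begin{theorem}\label{free}
Let $q=\tp(x/M)$ be a minimal type in $\bdcf$, where $M$ is a model and $x$ is a finite real tuple. Assume that $\acl(Mx)$ has a finite $p$-basis over $M$, which holds for example if it has finite transcendence degree over $M$. Then the conclusion of Theorem \ref{main} holds for $q$.
\end{theorem}

We do not know whether the assumption on the $p$-basis can be removed when $\dim_{\ka}B>2$.

The paper is organized as follows. Section \ref{secprel} contains the algebraic and model-theoretic preliminaries. In Section \ref{secpure}, we prove Theorem \ref{pure}. In Section \ref{secop}, we bring in the operators and prove Theorems \ref{main} and \ref{free}. In Section \ref{secend}, we discuss what remains open.

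\section{Closed subfields and minimal types}\label{secprel}

All fields have characteristic $p$. We write $E^p$ for the field of $p$-th powers of $E$, and $E^{\sep}$ for its separable closure.

\subsection{Separable extensions}
For a separable extension $M\subseteq E$, let $\imp(E/M)$ be the size of a $p$-basis of $E$ over $M$. We say that $E$ is \emph{relatively perfect} over $M$ if $\imp(E/M)=0$, that is, if $E=ME^p$. We use the following standard facts (see \cite[\S 26]{Mat}).
\begin{itemize}
\item[(S1)] An extension $E\subseteq F$ is separable if and only if the following holds. Whenever $x_0=\sum_{i=1}^mc_i^px_i$, where $x_0,\ldots,x_m\in E$, $c_i\in F$, and $x_1,\ldots,x_m$ are linearly independent over $F^p$, all the $c_i$ belong to $E$. Hence the subfields over which $F$ is separable are closed under intersections.
\item[(S2)] Let $M\subseteq E\subseteq F$ with $F/M$ separable, and let $z$ be a $p$-basis of $E$ over $M$. Then $F/E$ is separable if and only if $z$ is $p$-independent over $M$ in $F$.
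\item[(S3)] If $z$ is a $p$-basis of a separable extension $E/M$, then $z$ is algebraically independent over $M$ and $E$ is formally \'etale over $M(z)$. The monomials $z^\alpha$ with exponents below $p^n$ form a basis of $E$ over $ME^{p^n}$.
\end{itemize}

\begin{lemma}\label{core}
Let $E/M$ be separable and put $E_\infty=\bigcap_nME^{p^n}$.
\begin{enumerate}
\item The field $E_\infty$ is relatively perfect over $M$, and relatively separably closed in $E$.
\item If $y_1,\ldots,y_m\in E$ are linearly independent over $E_\infty$, then they are linearly independent over $ME^{p^n}$ for large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t$ be a $p$-basis of $M$. An element $f\in E_\infty$ is uniquely of the form $\sum t^\alpha f_\alpha^p$, with $f_\alpha\in E$ and exponents below $p$. Since $f\in M(ME^{p^n})^p$, uniqueness gives $f_\alpha\in ME^{p^n}$ for every $n$. So $E_\infty$ is relatively perfect. The rest of (1) holds because $E$ is purely inseparable over each $ME^{p^n}$.

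For (2), take the $E$-span of the space of linear relations among the $y_i$ over $ME^{p^n}$. These spans decrease with $n$, so they stabilize. The reduced echelon basis of the stable one has entries in $E_\infty$, so it is empty.
\end{proof}

The next lemma expresses the continuity of the coefficients in (S1).

\begin{lemma}\label{cont}
Let $D\subseteq A\subseteq N\subseteq F$ be fields, where $A$ is the smallest subfield of $F$ containing $D$ over which $F$ is separable. Let $\LL$ be a valued field with valuation ring $\OO$ and residue field $N$, and let $j:A\to\LL^{\sep}$ be an embedding. If $j(x)\in\OO$ and $\res j(x)=x$ for all $x\in D$, then the same holds for all $x\in A$.
\end{lemma}
\begin{proof}
The elements $x\in A$ with this property form a subfield $A_1\supseteq D$. It suffices to check (S1) for $A_1\subseteq F$. Let $x_0=\sum c_i^px_i$ be as in (S1), with all $x_i\in A_1$. Then $c_i\in A$.

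The elements $x_1,\ldots,x_m$ are linearly independent over $N^p$. Dividing by a coefficient of least value and taking residues, we get
\[
\val\Big(\sum_{i\geqslant1} d_i^p\,j(x_i)\Big)=\min_i\val(d_i^p)\qquad\text{for all }d_i\in\LL .
\]
In particular, $j(x_1),\ldots,j(x_m)$ are linearly independent over $\LL^p$. Since $\LL^{\sep}/\LL$ is separable, (S1) gives $j(c_i)\in\LL$. The displayed formula then gives $j(c_i)\in\OO$. Taking residues, we get $\res j(c_i)=c_i$.
\end{proof}

\subsection{Closed subfields}
In this subsection and the next, $\CC$ is a monster model of either $\scf_{p,\infty}$ or $\bdcf$. A \emph{model} is a small elementary substructure of $\CC$. A \emph{constant} of a $B$-field is an element $x$ with $\partial(x)=x\otimes1$, and a $B$-field $E$ is \emph{strict} if its field of constants is $E^p$. We need the following from \cite[Sections 2 and 4]{BHKK}.
\begin{itemize}
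\item In any $B$-field, $p$-th powers are constants. Operators extend uniquely to fraction fields, separable algebraic extensions and tensor products.
\item Every $B$-field extension of a strict $B$-field is separable.
\item Models of $\bdcf$ are strict, and as pure fields they are models of $\scf_{p,\infty}$. The theory is stable and not superstable.
\item Isomorphisms between strict $B$-subfields of $\CC$ are elementary (quantifier elimination).
\end{itemize}
Thus a $B$-subfield $E\subseteq\CC$ is strict if and only if $\CC/E$ is separable.

\begin{definition}
A subfield $E\subseteq\CC$ is \emph{closed} if it is separably closed, $\CC/E$ is separable, and, in the case of $\bdcf$, $E$ is a $B$-subfield.
\end{definition}

In both theories, isomorphisms between closed subfields are elementary, and $\acl(A)$ is the smallest closed subfield containing $A$. For $\scf_{p,\infty}$, see \cite{De88}. For $\bdcf$, it is clear that $\acl(A)$ is closed. Conversely, let $E$ be closed and let $N\supseteq E$ be a model. Embed the fraction field of $N\otimes_EN$ in $\CC$ over the first factor. The second factor is then a conjugate of $N$ over $E$ which meets $N$ in $E$, so $\acl(E)=E$.

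\begin{lemma}\label{basic}
Let $M$ be a model.
\begin{enumerate}
\item If $E\subseteq\CC$ is relatively perfect over $M$, then $E^{\sep}$ is closed. Every field isomorphism over $M$ between two such fields is elementary.
\item Let $E_1,E_2\supseteq M$ be closed and independent over $M$. Then they are linearly disjoint over $M$, and $\acl(E_1E_2)=(E_1E_2)^{\sep}$. The union of their $p$-bases over $M$ is a $p$-basis of this field over $M$.
\item In $\bdcf$, closed fields which contain $M$ and are algebraically independent over $M$ are independent over $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use (S2) and the identity $\partial(my^p)=\partial(m)y^p$.

For (2), recall that $\tp(E_2/E_1)$ is finitely satisfiable in $M$. So elements of $E_1$ which are linearly dependent over $E_2$, or $p$-dependent over $E_2$ in $\CC$, are already so over $M$. Now apply (S2).

For (3), let $E_2'$ be a conjugate of $E_2$ over $M$ which is independent from $E_1$. Both $E_1E_2$ and $E_1E_2'$ are isomorphic, as $B$-fields, to the fraction field of $E_1\otimes_ME_2$. The second is strict by (2), hence so is the first, and the isomorphism is elementary.
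\end{proof}

\subsection{Minimal types}
By a minimal type we mean a stationary type of $\UU$-rank one. We may always pass to its non-forking extension to a model $M$. Until Section \ref{sectri}, minimal types are types of finite real tuples. For $q=\tp(x/M)$ minimal, put
\[
\imp(q)=\imp(\acl(Mx)/M).
\]
By Lemma \ref{basic}(2), this does not change under non-forking extensions to larger models. By (S2), $\imp(q)=0$ if and only if $\acl(Mx)\subseteq M\CC^p$.

\begin{lemma}\label{mincore}
Let $\tp(x/M)$ be minimal, and let $M\subseteq E\subseteq\acl(Mx)$ be a separably closed field. If $E$ is not relatively perfect over $M$, then $\bigcap_nME^{p^n}=M$.
\end{lemma}
\begin{proof}
By Lemmas \ref{core}(1) and \ref{basic}(1), the intersection is closed and relatively perfect. By minimality, it is either $M$ or $\acl(Mx)$. In the second case it equals $E$.
\end{proof}

We use two substantial known results. In the first, $\mult$ denotes the number of realizations of an algebraic type.

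\begin{fact}[Hrushovski \cite{Hr92}; see also {\cite[Chapter 2]{Pi}}]\label{unimod}
Let $q\in S(M)$ be a minimal type in a stable theory, and assume that $q$ is not locally modular. Then there are finite tuples $w,w'$ of the same length, each consisting of independent realizations of $q$, such that $\acl(Mw)=\acl(Mw')$ and $\mult(w'/Mw)\neq\mult(w/Mw')$.
\end{fact}

\begin{fact}[Hrushovski, Delon]\label{delon}
Let $K$ be a saturated separably closed field of finite non-zero degree of imperfection. Every minimal type of $K$ which is not locally modular is non-orthogonal to the generic type of $K^{p^\infty}$.
\end{fact}

Fact \ref{delon} is proved in \cite{Hr96} for types of finite transcendence degree, using \cite{HZ}. Delon \cite{De98} extended the Zariski property, and with it the dichotomy, to all minimal types. See also \cite{BD}.

\begin{lemma}\label{orbit}
If $q\in S(M)$ is minimal and not locally modular, then there are a finite tuple $w$ of independent realizations of $q$ and $\rho\in\aut(\CC/M)$ such that $\rho(w)\in\acl(Mw)$ and the tuples $\rho^i(w)$, for $i\geqslant0$, are distinct.
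\end{lemma}
\begin{proof}
Take $w,w'$ from Fact \ref{unimod}, and $\rho$ with $\rho(w)=w'$. For interalgebraic tuples, put $\Delta(x,y)=\mult(y/Mx)/\mult(x/My)$. If $x,y,z$ are interalgebraic, then $\Delta(x,y)=\mult(xyz/Mx)/\mult(xyz/My)$, so $\Delta(x,y)\Delta(y,z)=\Delta(x,z)$. Hence $\Delta(w,\rho^i(w))=\Delta(w,w')^i\neq1$ for $i>0$.
\end{proof}

The next lemma is the usual two-dimensional family of plane curves, in convenient coordinates. One should think of $a$ as a point on a curve, and of $u,g$ as the points of that curve above two fixed abscissas.

\begin{lemma}\label{config}
Let $q\in S(M)$ be minimal and not locally modular. After replacing $M$ by a larger, $\aleph_1$-saturated model, there are realizations $a_1,a_2,u,g$ of $q$ with the following properties, where $a=(a_1,a_2)$.
\begin{enumerate}
\item The points $a_1,a_2,u$ are independent over $M$, and $g\in\acl(Mau)$.
\item We have $\UU(a/Mug)=1$ and $a_1\notin\acl(Mug)$. The pair $(u,g)$ has rank two over $M$, and is interalgebraic over $M$ with $\cb(\stp(a/Mug))$.
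\item There is $\sigma\in\aut(\CC/\acl(Ma))$ such that $\sigma(u)\notin\acl(Mau)$, the points $u,g,\sigma(u),\sigma(g)$ are independent over $M$, and $a$ is algebraic over them and $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $q$ is not locally modular, there is a pair of realizations with a strong type of rank one whose canonical base $c$ has rank at least two over $M$ (see \cite[Chapter 2]{Pi}). Neither member of the pair is algebraic over $Mc$, as otherwise $c$ would have rank one. Let $(x_i,y_i)_i$ be a Morley sequence in this type over $Mc$.

Adjoin the terms of the sequence to $M$ one at a time. As long as $c$ is not algebraic over the base, the next term has rank two over the base, so it lowers the rank of $c$ by exactly one. Hence, after enlarging $M$, we may assume that $\UU(c/M)=2$. Then $c$ is algebraic over $M$ and any two terms.

Now add $x_2,x_3$ to $M$, and extend to an $\aleph_1$-saturated model independently from the rest. Put $a=(x_1,y_1)$, $u=y_2$ and $g=y_3$. This gives (2). We also have $c\in\acl^{\eq}(Mau)$ and $\UU(ac/M)=3$, which gives (1).

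For (3), choose $\sigma$ fixing $\acl(Ma)$ with $\sigma(u)\notin\acl(Mau)$. If $a$ were not algebraic over $M,u,g,\sigma(u),\sigma(g)$, then its strong type over this set would be based both on $c$ and on $\sigma(c)$. This would give $\sigma(u)\in\acl(Mug)\subseteq\acl(Mau)$, which is false. So $a$ is algebraic over these four points, and their rank is $\UU(a,u,\sigma(u)/M)=4$.
\end{proof}

\section{Pure fields}\label{secpure}

In this section $\CC\models\scf_{p,\infty}$, and $q\in S(M)$ is minimal and not locally modular. We fix $M,a,u,g,\sigma$ as in Lemma \ref{config}, and then $w,\rho$ as in Lemma \ref{orbit}. Let $X$ be the set of realizations of $q$. Relatively definable subsets of $X$ are finite or cofinite.

\subsection{An auxiliary field}
We first note that $\imp(q)=0$. Otherwise, take $x\in X$ and $f\in\acl(Mx)\setminus M\CC^p$. By (S2), all elements outside $M\CC^p$ have the same type over $M$. So all elements of $f+\CC^p$ realize $\tp(f/M)$, and by Lemma \ref{basic}(2) none of them is independent from $f$. This contradicts $\UU(f/M)=1$.

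Fix a $p$-basis $t$ of $M$. For $x\in X$ and $r\geqslant0$, each coordinate of $x$ is uniquely a finite sum $\sum t^\alpha x_\alpha^{p^r}$ with exponents below $p^r$. Let $\lambda_r(x)$ be the tuple of all the non-zero $x_\alpha$. Its index set does not depend on $x\in X$. We use the same notation for finite tuples $x$ of points of $X$. The fields $M(\lambda_r(x))$ increase with $r$, and their union is relatively perfect over $M$. Hence
\[
\acl(Mx)=\bigcup_rM(\lambda_r(x))^{\sep}.
\]
So we can fix $r$ such that
\begin{equation}\label{level}
\begin{gathered}
g\in M(\lambda_r(a,u))^{\sep},\qquad \rho(w)\in M(\lambda_r(w))^{\sep},\\
a\in M\big(\lambda_r(u,g,\sigma(u),\sigma(g))\big)^{\sep}.
\end{gathered}
\end{equation}
We define
\[
\KK=M\big(\lambda_r(x):x\in X\big)^{\sep}.
\]
This field is invariant under $\aut(\CC/M)$. The extension $\KK\subseteq\CC$ need not be separable, and $\KK$ need not be relatively perfect over $M$.

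\begin{definition}
A field $M\subseteq E\subseteq\KK$ is \emph{$\KK$-closed} if it is separably closed and $\KK/E$ is separable. For a finite tuple $x$ of points of $X$, let $\gen{x}$ be the smallest $\KK$-closed field containing $x$.
\end{definition}

Automorphisms of $\CC$ over $M$ commute with the operation $x\mapsto\gen{x}$.

\begin{lemma}\label{hull}
Let $x,y$ be finite tuples of points of $X$.
\begin{enumerate}
\item We have $M(\lambda_r(x))^{\sep}\subseteq\gen{x}\subseteq\acl(Mx)$.
\item If $x$ and $y$ are independent over $M$, then $\gen{x}$ and $\gen{y}$ are linearly disjoint over $M$, and $\gen{x,y}=(\gen{x}\gen{y})^{\sep}$. The union of their $p$-bases over $M$ is a $p$-basis of $\gen{x,y}$ over $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The monomials $t^\alpha$ with exponents below $p^r$ are linearly independent over $\KK^{p^r}$. Moreover, $\gen{x}$ and $\KK^{p^r}$ are linearly disjoint over $\gen{x}^{p^r}$. This gives the first inclusion. For the second, we check (S1) for $\KK\cap\acl(Mx)\subseteq\KK$. The coefficients $c_i\in\KK$ in (S1) are unique. So they are fixed by every automorphism of $\CC$ fixing $M$ and the $x_i$, and they belong to $\acl(Mx)$.

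(2) Linear disjointness follows from (1) and Lemma \ref{basic}(2). By (S2), it remains to show that a $p$-basis of $\gen{y}$ over $M$ is $p$-independent over $\gen{x}$ in $\KK$. Suppose that $z=(z_1,\ldots,z_m)$ is part of this $p$-basis, and
\[
z_1\in\KK^p(f,z_2,\ldots,z_m)
\]
for a finite tuple $f$ from $\gen{x}$. This involves finitely many elements of $\KK$. They are separably algebraic over $\mathbb{F}_p(F,\lambda_r(x'))$ for some finite $F\subset M$ and some finite tuple $x'$ of points of $X$.

Choose a countable model $M_0\preccurlyeq M$ which contains $F$ and the monomials used to define $\lambda_r$, and over which $q$ and $\tp(fz/M)$ do not fork. Then $f$ and $z$ are independent over $M_0$. By saturation, $\tp(f/M_0)$ has a realization in $M$, and this realization is also independent from $z$ over $M_0$. So there is $\tau\in\aut(\CC/M_0z)$ with $\tau(f)\subset M$.

Each point of $\tau(x')$ realizes $q|_{M_0}$, so it lies in $X$ or in $M$. In both cases $\tau(\lambda_r(x'))\subset\KK$. Hence $\tau$ sends our finitely many elements of $\KK$ into $\KK$. We get $z_1\in M\KK^p(z_2,\ldots,z_m)$, which contradicts (S2) for $\gen{y}\subseteq\KK$.
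\end{proof}

\subsection{Finiteness of $p$-bases}
The following is the central step of the paper.

\begin{prop}\label{key}
For every $x\in X$, the field $\gen{x}$ has a finite $p$-basis over $M$.
\end{prop}
\begin{proof}
The fields $\gen{x}$, for $x\in X$, are all isomorphic over $M$. Suppose that their $p$-bases are infinite. These are countable by Lemma \ref{hull}(1). Put
\[
A=\gen{a},\qquad H=\gen{u},\qquad G=\gen{g},\qquad N=\gen{a,u}.
\]
Let $H',G',N'$ be the images of $H,G,N$ under $\sigma$, and put $P_0=HGH'$ and $P=P_0G'$. Lemmas \ref{config} and \ref{hull}, together with \eqref{level}, give the following.
\begin{itemize}
\item The map $\sigma$ is the identity on $A$, and $G\subseteq N=(AH)^{\sep}$.
\item The fields $N$ and $N'$ are algebraically independent over $A$. Since $N/A$ is regular, they are linearly disjoint over $A$.
\item The fields $P_0$ and $G'$ are linearly disjoint over $M$.
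\item The field $P^{\sep}$ is $\KK$-closed and contains $a$. So it contains $A$, $N$ and $N'$.
\end{itemize}

\smallskip
\noindent\emph{Step 1: we place $N'$ infinitesimally close to $N$.}
Let $z=(z_i)_i$ be a $p$-basis of $H$ over $M$. It is also a $p$-basis of $N$ over $A$. Choose real numbers $\gamma_i\in[1,2]$ and $\delta\in(0,1)$ which together are linearly independent over $\mathbb{Q}$. Let $\Gamma$ be the $\mathbb{Q}$-span of the $\gamma_i$. Let $\LL=N((s^{\mathbb{R}}))$ be the Hahn field, with valuation ring $\OO$, and put $\LL_0=N((s^{\Gamma}))$.

Let $N[[S]]$ be the completion of the polynomial ring in variables $S_i$ with respect to total degree. By (S3), there is a unique $A$-algebra map $\theta_0:N\to N[[S]]$ lifting the identity, with $\theta_0(z_i)=z_i+S_i$. The substitution $S_i\mapsto s^{\gamma_i}$ is injective. Composing with it, we get an $A$-embedding
\[
\theta:N\to\OO\cap\LL_0,\qquad \theta(y)\equiv y\pmod{s\OO}.
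\]

We claim that $\theta(H)$ and $N$ are linearly disjoint over $M$. Let $y_1,\ldots,y_m\in H$ be linearly independent over $M$. By Lemmas \ref{mincore} and \ref{core}(2), they are linearly independent over $MH^{p^n}$ for some $n$. Write $y_l=\sum_\alpha y_{l,\alpha}z^\alpha$, with $y_{l,\alpha}\in MH^{p^n}$ and exponents below $p^n$. After discarding all monomials divisible by some $S_i^{p^n}$, the series $\theta_0(y_l)$ becomes
\[
\sum_\alpha y_{l,\alpha}(z+S)^\alpha .
\]
The polynomials $(z+S)^\alpha$ are linearly independent over $N$, and so are the vectors $(y_{l,\alpha})_\alpha$. This proves the claim.

It follows that $\theta(N)$ and $N$ are algebraically independent over $A$, hence linearly disjoint over $A$. So there is an embedding
\[
\iota:NN'\to\LL_0,\qquad \iota|_N=\mathrm{id},\qquad \iota\circ\sigma|_N=\theta .
\]

\smallskip
\noindent\emph{Step 2: we perturb $G'$ along a deep element of its $p$-basis.}
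The extension $P\subseteq P(a)$ is finite and separable. Let $\xi\in M(a)$ be a primitive element, with minimal polynomial $\Phi\in P[Y]$. Write $a=\Psi(\xi)$, where $\Psi$ is a tuple of polynomials over $P$. There is a finite tuple $f$ from $G$ such that the coefficients of $\Phi$ and $\Psi$ are rational functions of $\sigma(f)$ over $P_0$.

The element $\xi\in\LL$ is a simple root of $\iota(\Phi)$, and $\LL$ is henselian. So there is a real number $\eta$ with the following property:
\begin{itemize}
\item[$(*)$] if $\iota^*:P\to\LL$ is an embedding which agrees with $\iota$ on $P_0$, and $\val(\iota^*\sigma(f)-\theta(f))>\eta$ coordinatewise, then $\iota^*$ extends to an embedding $P(a)\to\LL$ with $\val(\iota^*(a)-a)>0$ coordinatewise.
\end{itemize}
Choose $n$ with $p^n\delta>\eta$, and fix a $p$-basis of $G$ over $M$. The tuple $f$ lies in the field generated over $MG^{p^n}$ by finitely many elements of this $p$-basis. Let $y_*$ be an element of the $p$-basis different from all of them.

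By (S3), there is an $M$-algebra map
\[
\psi:G\to G[[\varepsilon]],\qquad \psi(y)=\sum_k\psi_k(y)\varepsilon^k,\qquad \psi_0=\mathrm{id},
\]
which sends $y_*$ to $y_*+\varepsilon$ and fixes the other elements of the $p$-basis. We have $\psi(f)\equiv f\pmod{\varepsilon^{p^n}}$. Define an $M$-embedding
\[
\theta^*:G\to\OO,\qquad\theta^*(y)=\sum_k\theta(\psi_k(y))\,s^{k\delta}.
\]
Then
\begin{equation}\label{move}
\val(\theta^*(f)-\theta(f))\geqslant p^n\delta>\eta,\qquad \theta^*(y_*)=\theta(y_*)+s^{\delta}.
\end{equation}

Consider the map $P_0\otimes_MG\to\LL$ given by $\iota$ and $\theta^*$. If we keep only the terms with exponents in $\Gamma$, we obtain the map given by $\iota$ and $\theta$, which is injective. So our map is injective too. It therefore defines an embedding $\iota^*:P\to\LL$, with $\iota^*=\iota$ on $P_0$ and $\iota^*\sigma=\theta^*$ on $G$. We extend $\iota^*$ to $P(a)$ using $(*)$, and then arbitrarily to an embedding $\iota^*:P^{\sep}\to\LL^{\sep}$.

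\smallskip
\noindent\emph{Step 3: the field $A$ stays integral.}
Let $A_0$ be the smallest subfield of $\KK$ containing $M(a)$ over which $\KK$ is separable, so that $A=A_0^{\sep}$. By $(*)$, the map $\iota^*$ sends $M(a)$ into $\OO$ and reduces to the identity there. By Lemma \ref{cont}, the same holds on $A_0$. The residue field $N$ contains $A$, so Hensel's lemma gives $\iota^*(A)\subseteq\OO$. The reduction of $\iota^*|_A$ is an automorphism $\tau$ of $A$ over $A_0$.

\smallskip
\noindent\emph{Step 4: the contradiction.}
Consider the two embeddings of $N$ given by
\[
j_1=\iota^*|_N,\qquad j_2=\iota^*\circ\sigma|_N .
\]
They agree on $A$. On $H$, they are the identity and $\theta$ respectively. So both send $A\otimes_MH$ into $\OO$, and they are congruent modulo $s\OO$ there. Their common reduction is $\tau\otimes\mathrm{id}$, which is injective. Hence both send the field $AH$ into $\OO$, and they are congruent modulo $s\OO$ on $AH$.

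The element $y_*\in G$ is separably algebraic over $AH$. Let $Q$ be its minimal polynomial. The polynomials $j_1(Q)$ and $j_2(Q)$ are congruent modulo $s\OO$, and their common reduction is separable. Their respective roots
\[
j_1(y_*)=y_*,\qquad j_2(y_*)=\theta^*(y_*)
\]
have the same residue, so they are congruent modulo $s\OO$. But by \eqref{move}, their difference has value $\delta<1$.
\end{proof}

\subsection{Reduction to finite degree of imperfection}

\begin{proof}[Proof of Theorem \ref{pure}(1)]
By Proposition \ref{key} and Lemma \ref{hull}(2), the field $\gen{w}$ has a finite $p$-basis $z$ over $M$. By \eqref{level}, we have $\rho(\gen{w})=\gen{\rho(w)}\subseteq\gen{w}$. So the finite tuples $\rho(z)$ and $\lambda_r(w)$ lie in $M\KK^p(z)$. Hence there is a finite set $F\subset M$ such that, with
\[
K_F=\mathbb{F}_p\big(F,\lambda_r(x):x\in X\big)^{\sep},\qquad C=F\cup z,
\]
both tuples lie in $K_F^p(C)$. The automorphism $\rho$ fixes $F$ and preserves $K_F$, so it maps $K_F^p(C)$ into itself. Therefore $\lambda_r(\rho^i(w))\subset K_F^p(C)$ for all $i\geqslant0$. By Lemma \ref{orbit},
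\begin{equation}\label{many}
\lambda_r(x)\subset K_F^p(C)\quad\text{for infinitely many }x\in X.
\end{equation}

For $n\geqslant0$, put $K_n=\CC^{p^n}(F,\lambda_r(x):x\in X)$. This field is separably closed, so it contains $K_F$. For one $x\in X$, and hence for all of them, $\lambda_r(x)$ lies in the extension of $\CC^{p^n}$ by a fixed finite subset of $M$. So $K_n$ is a finite extension of $\CC^{p^n}$, and it is definable. By \eqref{many} and minimality, $\lambda_r(x)\subset K_n^p(C)$ for all but finitely many $x\in X$.

The field $K_{n+1}$ is generated over $\CC^{p^{n+1}}(F)$ by the tuples $\lambda_r(x)$ for finitely many $x\in X$. It is invariant under $\aut(\CC/M)$, so these points can be chosen outside the finite exceptional set. Thus
\[
K_{n+1}\subseteq K_n^p(C).
\]
Since $K_0=\CC$, induction gives $K_n\subseteq\CC^{p^n}(C)$ for all $n$. Finally, add to $C$ the finitely many elements of $t$ used in the definition of $\lambda_r$. Then the coordinates of all points of $X$ lie in $\bigcap_n\CC^{p^n}(C)$.
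\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}(2)]
Enlarge $M$ to an $\aleph_1$-saturated model containing $C$, and let $X$ now denote the set of realizations of the non-forking extension of $q$ to $M$. Put $K=\bigcap_n\CC^{p^n}(C)$. This is a type-definable separably closed field with $K^{p^\infty}=\Cinf$. By compactness, $K=K^p(C)$, so $K$ has a finite $p$-basis $c\subseteq C$. If $c$ is empty, then $K=\Cinf$ and we are done. So assume that it is not.

The functions on $K$ giving the coordinates with respect to $c$ are relatively definable in $\CC$ over $C$. The field $K$ eliminates quantifiers in the language with $c$ and these functions \cite{De98}. So every definable set of the pure field $K$ is relatively definable in $\CC$. It follows that $K$ is saturated. Moreover, $M_1=M\cap K$ is an elementary subfield of $K$. By saturation of $M$, elements of $M$ which are linearly dependent over $K$ are linearly dependent over $M_1$. So $M$ and $K$ are linearly disjoint over $M_1$.

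For a small tuple $y$ from $K$, let $E_y$ be the algebraic closure of $M_1y$ in the structure $K$. Then $E_y\subseteq\acl(My)$ and $E_y=E_y^p(c)$. So $ME_y$ is relatively perfect over $M$. By Lemma \ref{basic}(1) and linear disjointness, we obtain:
\begin{itemize}
\item $\acl(My)=(ME_y)^{\sep}$, and hence $\acl(My)\cap K=E_y$;
\item the type of $y$ over $M_1$ in $K$ determines its type over $M$ in $\CC$.
\end{itemize}
Therefore $X$ is the set of realizations in $K$ of a complete type $q_1$ over $M_1$. This type is minimal, and it has the same pregeometry as $q$. By Fact \ref{delon}, $q_1$ is non-orthogonal in $K$ to the generic type of $\Cinf$. For minimal types, this means that non-algebraic realizations are interalgebraic over some set of parameters from $K$. By the first item, the same holds in $\CC$.
\end{proof}

\section{Minimal types in $\bdcf$}\label{secop}

From now on $\CC\models\bdcf$. We treat the cases $\imp(q)=0$ and $\imp(q)>0$ separately.

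\subsection{Relatively perfect types}

\begin{prop}\label{relperf}
Let $q\in S(M)$ be minimal, with $\imp(q)=0$. If $q$ is not locally modular, then it is non-orthogonal to the generic type of $\Cinf$.
\end{prop}
\begin{proof}
Let $X$ be the set of realizations of $q$, and let $x\in X$. The algebraic closure of $Mx$ in the pure field $\CC$ is contained in $M\CC^p$, so it is relatively perfect over $M$. By Lemma \ref{basic}(1), it equals $\acl(Mx)$, and $X$ is the set of realizations of a complete type $q_0$ over $M$ in the pure field. Composita of relatively perfect fields are relatively perfect, so the two structures induce the same pregeometry on $X$.

Thus $q_0$ is minimal and not locally modular. By Theorem \ref{pure}, there is a small set $D\supseteq M$ such that every point of $X$ outside the pure field algebraic closure of $D$ is interalgebraic over $D$ with an element of $\Cinf$. It remains to take such a point outside $\acl(D)$.
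\end{proof}

\subsection{Composita of fields of finite rank}
In general, a compositum of strict fields need not be strict. The next lemma rests on the freedom to choose the derivatives of a new $p$-th root, which is also exploited in \cite{KLM}.

\begin{lemma}\label{comp}
Let $M\preccurlyeq N$ be models. Let $(E_i)_i$ be a small family of strict $B$-subfields of $\CC$ containing $M$, all of whose elements have finite $\UU$-rank over $M$. Then the compositum $E$ of $N$ and the $E_i$ is strict.
\end{lemma}
\begin{proof}
Suppose that $c\in E\setminus E^p$ is a constant. The theory is not superstable, so there is $y\in\CC$ whose rank over $N$ is not finite. Take such a $y$ independent from $E$ over $N$, and put $E'=E\cdot\acl(Ny)$. By linear disjointness, $E'/E$ is separable, so $c\notin E'^p$.

Let $b$ be a non-zero element of the maximal ideal of $B$. Since $b^p=0$, the rule
\[
c^{1/p}\longmapsto c^{1/p}\otimes1+y\otimes b
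\]
extends the operator of $E'$ to the abstract field $E'(c^{1/p})$. Embed this $B$-field in $\CC$ over $N$. The fields $E_i$ and $\acl(Ny)$ are strict, so the embedding is elementary on each of them. The image of $y$ is definable over $N$ and the images of finitely many elements of the $E_i$. So it has finite rank over $N$, a contradiction.
\end{proof}

\subsection{Types which are not relatively perfect}
Call a $B$-field $L\supseteq M$ \emph{locally finite} over $M$ if it is a directed union of $B$-subfields which are finitely generated over $M$ as fields. This property is preserved by composita and separable closures.

\begin{lemma}\label{locfin}
Let $q=\tp(x/M)$ be minimal. If $\imp(q)$ is finite, or if the theory is $\dcf_p$, then $L=\acl(Mx)$ is locally finite over $M$.
\end{lemma}
\begin{proof}
Let $f\in L$. Suppose first that $z$ is a finite $p$-basis of $L$ over $M$. Then $f$ and all the components of $\partial(z)$ lie in $M(c^p,z)$ for some finite tuple $c$ from $L$. This field is a $B$-subfield.

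Suppose now that $\partial$ is a derivation, written as a map $\CC\to\CC$. If $f,\partial f,\partial^2f,\ldots$ were $p$-independent over $M$ in $L$, then $M(\partial f,\partial^2f,\ldots)^{\sep}$ would be a closed field strictly between $M$ and $L$. This contradicts minimality. So $\partial^nf\in M(c^p,f,\ldots,\partial^{n-1}f)$ for some $n\geqslant0$ and some finite tuple $c$ from $L$. This is a differential field containing $f$.
\end{proof}

In Step 3 below we adapt the method of Pillay and Ziegler \cite{PZ}, using Frobenius neighborhoods in place of jets. By itself, this method only says that a field of definition is generated by $p$-th powers over a model. Lemma \ref{comp} turns that information into a contradiction.

\begin{prop}\label{modular}
Let $q\in S(M)$ be minimal, with $\imp(q)>0$. If $\imp(q)$ is finite, or if the theory is $\dcf_p$, then $q$ is locally modular.
\end{prop}
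\begin{proof}
Suppose not, and take $M,a,u,g$ as in Lemma \ref{config}. Put $E=\acl(Ma)$. By Lemmas \ref{locfin} and \ref{basic}(2), it is locally finite over $M$. Let $N$ be a model containing $Mug$ and independent from $a$ over $Mug$. Let $F\supseteq M$ be the field of definition of the subspace
\[
I=\ker(E\otimes_MN\to\CC).
\]
Equivalently, $F$ is the smallest field between $M$ and $N$ such that $EF$ and $N$ are linearly disjoint over $F$.

\smallskip
\noindent\emph{Step 1: $F$ is a strict $B$-subfield whose elements have finite rank over $M$.}
Let $E_1,E_2,\ldots$ be conjugates of $E$ over $N$ which are independent over $N$, and let $D$ be their compositum. The fields $NE_i$ are linearly disjoint over $N$. So $FD$ and $N$ are linearly disjoint over $F$.

The field $F$ is generated over $M$ by the coefficients of relations $e_0=\sum_{l=1}^mn_le_l$, where $e_l\in E$, $n_l\in N$, and $e_1,\ldots,e_m$ are linearly independent over $N$. The conjugates of $(e_1,\ldots,e_m)$ in $E_1,\ldots,E_m$ form an invertible matrix, again by linear disjointness. So $n_l\in D$ by Cramer's rule. Hence $F=N\cap D$. By Lemma \ref{comp}, $D$ is strict, and the claim follows.

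\smallskip
\noindent\emph{Step 2: $u\in\acl(F)$.}
By Lemma \ref{basic}(2), $a_2$ is field-algebraic over $N\cdot\acl(Ma_1)$. By linear disjointness, it is field-algebraic over $F\cdot\acl(Ma_1)$. So $\UU(a/F)=1=\UU(a/N)$, and $\cb(\tp(a/N))$ is algebraic over $F$. Now apply Lemma \ref{config}(2).

\smallskip
\noindent\emph{Step 3: if $M'$ is a model containing $E$, then $F\subseteq M'\CC^p$.}
Put $R=E\otimes_M\CC$, and consider the following kernels:
\[
J=\ker\big(R\to EN\otimes_N\CC\big),\qquad
J_n=\ker\big(R\to EN\otimes_{N(EN)^{p^n}}\CC\big).
\]
We have $J=I\otimes_N\CC$, so $F$ is the field of definition of $J$. The field $EN$ is contained in $\acl(Na_1)$, which is not relatively perfect over $N$. By Lemma \ref{mincore}, $\bigcap_nN(EN)^{p^n}=N$. By Lemma \ref{core}(2), $J=\bigcap_nJ_n$. So it suffices to show that each subspace $J_n\subseteq R$ is defined over $M'\CC^p$.

Put $R_n=E\otimes_{ME^{p^n}}M'$. The kernel of the surjection $R\to R_n\otimes_{M'}\CC$ is defined over $M'$ and is contained in $J_n$. The image of $J_n$ is stable under the operator, since all our maps are maps of $B$-rings. By local finiteness, $R_n$ is a directed union of finite-dimensional $M'$-subspaces $V$ which are stable under the operator.

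Each such $V$ has a basis of constants. Indeed, let the operator act on a basis of $V$ by a matrix $\Theta\in\mathrm{GL}_m(M'\otimes_{\ka}B)$, which is the identity modulo the maximal ideal of $B$. For a matrix $Y$ of indeterminates, the rule $\partial(Y)=\Theta^{-1}Y$ makes $M'(Y)$ a $B$-field extension of $M'$. So the equation $\Theta\,\partial(Y)=Y$ has a solution in $\mathrm{GL}_m(M')$, and this solution gives the required basis.

In such a basis, the operator acts on $V\otimes_{M'}\CC$ coordinatewise. Let $v$ belong to the reduced echelon basis of a stable subspace. The components of $\partial(v)-v\otimes1$ lie in that subspace and vanish at all pivots, so they are zero. Thus the entries of $v$ are constants, that is, elements of $\CC^p$. Hence the image of $J_n$ is defined over $M'\CC^p$, and so is $J_n$.

\smallskip
\noindent\emph{Step 4.}
Since $u\notin E$, we can choose a model $M'\supseteq E$ with $u\notin M'$. By Step 1 and Lemma \ref{comp}, the field $(M'F)^{\sep}$ is closed. By Steps 2 and 3,
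\[
\acl(M'u)\subseteq(M'F)^{\sep}\subseteq M'\CC^p .
\]
So $\imp(q)=0$, a contradiction.
\end{proof}

\subsection{The trichotomy}\label{sectri}
The theory $\dcf_p$ does not eliminate imaginaries (see \cite[Section 5.2]{BHKK}). The following is enough for our purposes.

\begin{lemma}\label{imag}
Let $M$ be a model of $\bdcf$, and let $e\notin\acl^{\eq}(M)$ be an imaginary. Then $\acl^{\eq}(Me)$ contains an element of $\CC\setminus M$.
\end{lemma}
\begin{proof}
Choose a small closed field $E\supseteq M$ with $e\in\dcl^{\eq}(E)$, and a Morley sequence $(E_i)_{i<\omega}$ in $\stp(E/Me)$. The fields $E_0$ and $E_1$ are dependent over $M$. By Lemma \ref{basic}(3), they are algebraically dependent over $M$.

Regard the sequence as an indiscernible sequence over $M$ in the algebraic closure of the pure field $\CC$. It is a Morley sequence over $M$ and the canonical base of its average type. So this canonical base contains an element $f$ which is transcendental over $M$. The canonical base lies in the perfect closure of the compositum of any infinite subsequence. Hence some $f^{p^n}$ lies both in the compositum of the even terms and in the compositum of the odd terms. These two fields are independent over $Me$, so $f^{p^n}\in\acl^{\eq}(Me)$.
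\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{free}]
By Lemma \ref{imag}, a minimal imaginary type over a model is interalgebraic with a minimal real type. So we may assume that $q$ is a real type over a model.

Suppose that $q$ is not locally modular. Then $\imp(q)=0$ by Proposition \ref{modular}, and case (3) holds by Proposition \ref{relperf}. If $q$ is locally modular and non-trivial, then case (2) holds by Hrushovski's group existence theorem \cite[Chapter 5]{Pi}.

The three cases exclude each other. Indeed, triviality and local modularity are preserved under non-orthogonality, the generic type of a minimal group is non-trivial, and the generic type of $\Cinf$ is not locally modular.
\end{proof}

\begin{cor}
Let $q=\tp(x/M)$ be a minimal type of a finite real tuple over a model of $\dcf_p$ or $\scf_{p,\infty}$. If $\acl(Mx)$ has transcendence degree greater than one over $M$, then $q$ is locally modular.
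\end{cor}
\begin{proof}
By Lemma \ref{basic}(2), this transcendence degree is invariant under non-forking extensions and non-orthogonality. For $y\in\Cinf\setminus M$, the field $\acl(My)=M(y^{1/p^n}:n\geqslant0)^{\sep}$ has transcendence degree one over $M$.
\end{proof}

\section{Remaining questions}\label{secend}

\subsection{Several operators}
For $\dim_{\ka}B>2$, our results leave open the minimal types $q$ with $\imp(q)$ infinite. The proof of Proposition \ref{modular} shows that such a type is locally modular if the algebraic closure of a realization is locally finite. Without local finiteness, the modules $R_n$ in that proof need not be spanned by constants. By Proposition \ref{relperf}, and since the generic type of $\Cinf$ is relatively perfect, the full trichotomy for $\bdcf$ is equivalent to the local modularity of all minimal types with $\imp(q)$ infinite.

\subsection{Zariski geometries}
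Zariski geometries enter our proof only through Fact \ref{delon}. Theorem \ref{pure}(1) and Proposition \ref{modular} do not depend on it. So a proof of the dichotomy in finite degree of imperfection which avoids Zariski geometries would give such a proof for $\scf_{p,\infty}$ and $\dcf_p$ as well.

\end{document}
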